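\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title[Sharp band width estimates]{Sharp Band Width Estimates and a Positive Mass Theorem for Hyperbolic Cross-Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a sharp inequality relating the width, boundary area, boundary mean curvature and topology of a Riemannian band of dimension $4$ to $7$, under a negative lower bound on its scalar or Ricci curvature. The topology enters through the Yamabe invariant of the separating hypersurfaces. The proof replaces $\mu$-bubbles by minimizers of a convex functional of the mean curvature. For hyperbolic cross-sections we identify the topological term with the hyperbolic volume. As a consequence, in these dimensions the extremal Kottler metric has the least mass among asymptotically locally hyperbolic manifolds that map to their hyperbolic conformal infinity with nonzero degree.
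\end{abstract}
\maketitle

\section{Introduction}

A negative lower curvature bound does not limit the size of a manifold. It does limit the width of a band whose boundary is convex enough, or small enough compared with its topology. What is the exact relation between these quantities?

A \emph{band} is a compact connected oriented manifold $(X^{n+1},g)$ whose boundary is split into two nonempty unions of components $\partial_\pm X$. Its width is $\operatorname{dist}(\partial_-X,\partial_+X)$. Mean curvatures are taken with respect to the outward normal, and $|\cdot|$ denotes volume.

For torical bands the area plays no role, and sharp estimates are due to Gromov \cite{G1,G2}, Zhu \cite{Zhu} and R\"ade \cite{Ra}. For three-dimensional bands of higher genus, Cruz \cite{Cr} found estimates that involve the boundary area; see also Lott \cite{Lo}. These arguments compare the area of one $\mu$-bubble with that of the boundary, so they do not see how the cross-sections shrink along the band. In the limit of infinite width they give sharp area bounds, as in Nunes \cite{Nu}, Moraru \cite{Mo}, Cruz \cite{Cr} and Chen--Jin \cite{CJ}.

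We measure the topology of a closed $n$-manifold by
\[
\V(\Sigma)=\inf\{|\Sigma|_\gamma : R_\gamma\ge -n(n-1)\}.
\]
If $\Sigma$ is connected with Yamabe invariant $\sigma\le0$, this is $(|\sigma|/n(n-1))^{n/2}$. Let $\V(X)$ be the infimum of $\V(\Sigma)$ over the hypersurfaces that separate $\partial_-X$ from $\partial_+X$. We treat two curvature conditions together:
\[
\text{(S)}\quad R_g\ge -n(n+1),\ \ m=\tfrac{n+1}2;\qquad\qquad
\text{(R)}\quad \Ric_g\ge -n,\ \ m=n .
\]
For $\kappa\ge0$ and $d>0$, let $y$ be the positive solution of
\begin{equation}\label{ode}
y''=m^2y-m(m-1)\kappa\,y^{1-2/m},\qquad y(0)=1,\quad y(d)=0 .
\end{equation}
Let $\kappa(H,d)$ be the value of $\kappa$ for which $y'(0)=-mH/n$, and put $\kappa(H,d)=0$ if $H\ge n\coth(md)$. In case (S) with $n=3$, for example,
\[
\kappa(H,d)=\big(\cosh 2d-\tfrac H3\sinh 2d\big)_+\big/\sinh^2d .
\]

\begin{theorem}\label{main}
Let $3\le n\le6$, and let $X^{n+1}$ be a band satisfying \textup{(S)} or \textup{(R)}. Then
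\[
\int_{\partial_+X}\kappa\big(H,\operatorname{dist}(\cdot,\partial_-X)\big)^{n/2}\ \ge\ \V(X).
\]
\end{theorem}

Nothing is assumed along $\partial_-X$. The models are the warped products
\begin{equation}\label{model}
dt^2+\varrho(t)^2\gamma,\qquad \varrho'^2=\varrho^2-1+\mu\varrho^{2-2m},\qquad\varrho(0)=0,\quad\mu>0,
\end{equation}
where $R_\gamma=-n(n-1)$, and $\gamma$ is Einstein in case (R). On the band $\{\eps\le t\le d\}$ the integral tends to $|\Sigma|_\gamma$ as $\eps\to0$.

If $X=Y\times[0,1]$ and $n\ne4$, then $\V(X)=\V(Y)$. For $n=3$ this holds because $\V$ is proportional to the simplicial volume \cite{An}. For $n\ge5$, $Y$ arises from any separating hypersurface by surgeries of codimension at least three \cite{Ra}, and these do not increase $\V$ \cite{PY}. So case (S) is sharp for every such $Y$. For hyperbolic cross-sections, including $n=4$, we use the following result.

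\begin{theorem}\label{hyp}
Let $(M^n,g_0)$ be closed, oriented and hyperbolic, with $n\ge3$. If a closed oriented manifold $N$ maps to $M$ with nonzero degree, then $\V(N)\ge|M|$. Hence $\V(X)\ge|M|$ whenever some map $X\to M$ has nonzero degree on $\partial_+X$.
\end{theorem}

The case $N=M$ was conjectured by Schoen \cite{Sc}. The inequality is known for $n=3$ by Perelman's work \cite{An}, under a Ricci bound by Besson--Courtois--Gallot \cite{BCG}, and up to a dimensional constant by \cite{OA}. We need the sharp constant, so we include a full proof.

In the next three statements $3\le n\le6$ and $M$ is as above.

\begin{corollary}\label{width}
Let $X$ satisfy \textup{(S)} or \textup{(R)} and map to $M$ with nonzero degree on $\partial_+X$. Suppose that $|\partial_+X|\le r^n|M|$ and $H\ge H_0\ge0$ on $\partial_+X$. Define $\mu$ by $H_0^2/n^2=1-r^{-2}+\mu r^{-2m}$. Then
\[
\operatorname{width}(X)\le\int_0^r\frac{d\varrho}{\sqrt{\varrho^2-1+\mu\varrho^{2-2m}}},
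\]
provided the radicand is positive on $(0,r)$. The bound is optimal.
\end{corollary}

Put $\mu_*=(m-1)^{m-1}/m^m$. For $H\ge0$ let $\kappa_\infty(H)\in[0,\frac m{m-1}]$ be the root of $1-\kappa+\mu_*\kappa^m=\min(H/n,1)^2$.

\begin{corollary}\label{complete}
Let $X^{n+1}$ be complete, oriented and noncompact, with compact mean-convex boundary. Suppose that it satisfies \textup{(S)} or \textup{(R)} and maps to $M$ with nonzero degree on $\partial X$. Then $\int_{\partial X}\kappa_\infty(H)^{n/2}\ge|M|$. In particular $|\partial X|\ge(\frac{m-1}m)^{n/2}|M|$.
\end{corollary}

Unlike the three-dimensional area bound of \cite{Cr}, this needs no bounded geometry. Now consider an end $(r_0,\infty)\times M$ on which
\[
g=\frac{dr^2}{r^2-1}+r^2\big(g_0+r^{-n-1}\mathsf h+o(r^{-n-1})\big),
\]
where the remainder keeps its order under $r\partial_r$. Its mass is $\mathfrak m=\frac{n+1}{2n}\fint_M\operatorname{tr}\mathsf h$.

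\begin{theorem}\label{mass}
Let $X^{n+1}$ be complete and oriented, with empty or compact mean-convex boundary and $R_g\ge-n(n+1)$. Suppose that $X$ has such an end, and that some map $X\to M$ has nonzero degree on its cross-section. Then
\[
\mathfrak m\ \ge\ -\frac1{n+1}\Big(\frac{n-1}{n+1}\Big)^{\frac{n-1}2}.
\]
\end{theorem}

The extremal Kottler metric attains this value. Bounds of this kind were proposed by Chru\'sciel--Simon \cite{CS}. Lee--Neves \cite{LN} proved one in dimension three for the supremum of the mass aspect. We do not classify the equality cases, and we do not obtain a Penrose term. The restriction $n\le6$ comes from the regularity of stable hypersurfaces.

To prove Theorem \ref{main} we minimize its left side over separating hypersurfaces. The \emph{first} variation yields the spectral inequality that a $\mu$-bubble gets from its second variation. Parts of the hypersurface that carry no topology can stay behind at no cost, and this makes the estimate sharp.

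\medskip\noindent\textbf{Outline of the paper.}
Section 2 introduces the functional. Section 3 proves Theorem \ref{main} and deduces its consequences, assuming Theorem \ref{hyp}. Sections 4 and 5 prove Theorem \ref{hyp}. They are independent of Sections 2 and 3 and have their own notation.

\section{The mean curvature functional}

Under either (S) or (R), the Gauss equation gives, on any hypersurface $\Sigma$,
\begin{equation}\label{gauss}
\Ric(\nu,\nu)+|A|^2\ge\tfrac mn(H^2-n^2)-\tfrac{m-1}{n-1}R_\Sigma .
\end{equation}
Note that $2\le m\le n$. Write $h(d)=n\coth(md)$, so that $-h'=\frac mn(h^2-n^2)$.

\begin{lemma}\label{kappa}
The function $\kappa$ is well defined and nonincreasing in both variables. On $\{H\le h(d)\}$ it is $C^1$ with $\kappa_H<0$, and
\begin{equation}\label{HJ}
|\kappa_H|\Big(\tfrac mn(H^2-n^2)+n(m-1)\kappa\Big)+\tfrac2nH\kappa-|\kappa_d|=0 .
\end{equation}
Moreover $\kappa^{m/2}$ is convex in $H$, and $\kappa^{m/2}\le C(1+|H|)$ locally uniformly in $d$. If $0\le H\le h(d)$, then $|\kappa_H|^{-1}\le n(m-1)d$.
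\end{lemma}

\begin{proof}
Write \eqref{ode} as $y''=f(y)$. Since $f(y)/y$ is nondecreasing, the positive solution exists, is unique, and lies above every nonnegative subsolution with no larger boundary values. It increases with $d$, and $y'(d)<0$.

The linearized equation has an integrable potential and the positive supersolution $y$. So it has a solution $\eta$ with $\eta(0)=1$, $\eta(d)=0$ and $0<\eta\le y$ on $[0,d)$. By the implicit function theorem, $H=-\frac nmy'(0)$ is $C^1$ in $(\kappa,d)$, and
\[
\partial_\kappa H=-n(m-1)\int_0^dy^{1-2/m}\eta<0 .
\]
If $H\ge0$, then $y$ is monotone because $y'^2$ is a function of $y$. Thus $y\le1$, which gives the last claim.

The subsolution $c\kappa^{m/2}\sin(\pi t/d)$ and the inequality $y''\le m^2y$ give $\kappa^{m/2}\le C(1+|H|)$. In particular $H\to-\infty$ as $\kappa\to\infty$.

With $\zeta=\kappa^{m/2}$, the term $\zeta^{2/m}y^{1-2/m}$ is concave in $(\zeta,y)$. The average of two solutions is therefore a subsolution for the averaged $\zeta$. Hence $H$ is convex and decreasing in $\zeta$, and so is its inverse function.

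Finally, \eqref{HJ} is the derivative at $t=0$ of the identity $\kappa(-\frac{ny'}{my},d-t)=\kappa\,y^{-2/m}$.
\end{proof}

Fix a smooth function $\rho$ on $X$ with $|\nabla\rho|\le1$, positive off $\partial_-X$ and equal to a multiple of $\operatorname{dist}(\cdot,\partial_-X)$ near $\partial_-X$. Such functions approximate the distance uniformly. We write $\kappa=\kappa(H,\rho(x))$ and $h=h(\rho(x))$. For $\delta>0$ and $p>n$ put
\[
Z(x,H)=\kappa^{n/2}+\delta\kappa^{p/2}+\delta(-H-2n)_+^p,\qquad\psi=-\partial_HZ,\qquad
\mathcal N(\Sigma)=\int_\Sigma Z .
\]
Then $Z$ is $C^1$ and convex in $H$, and $Z$ and $\psi$ vanish exactly for $H\ge h$. Given $\eps>0$, we choose $p$ so close to $n$ that
\begin{equation}\label{HJZ}
\psi\Big(\tfrac mn(H^2-n^2)+(1+\eps)n(m-1)\kappa\Big)+ZH-|\nabla_xZ|\ge0 .
\end{equation}
This can be checked for each summand of $Z$. For the first it follows from \eqref{HJ}. The second loses $(\frac2n-\frac2p)H\kappa$ in \eqref{HJ} when $H>0$, and $H/|\kappa_H|$ is bounded there by Lemma \ref{kappa}. For the third, use $H^2/p\le\frac mn(H^2-n^2)$ for $H\le-2n$.

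Lemma \ref{kappa} also shows that, as $H\to-\infty$ and away from $\partial_-X$,
\begin{equation}\label{growth}
Z\sim\delta|H|^p,\qquad\psi\sim\delta p|H|^{p-1},\qquad|\nabla_xZ|=O(Z).
\end{equation}

Call a smooth compact region $E\subset X$ \emph{admissible} if it contains a collar of $\partial_-X$ and misses $\partial_+X$. We write $\partial E$ for its interior boundary. Let $\mathcal N_*=\inf\mathcal N(\partial E)$ over admissible regions. Clearly $\mathcal N_*\le\mathcal N(\partial_+X)$.

\section{Proof of Theorem \ref{main} and its consequences}

\subsection{Existence of a minimizer}

\begin{proposition}\label{exist}
There are $C^{1,1}$ regions $E_j$ whose boundaries converge in $C^1$ to a closed $W^{2,p}$ immersed hypersurface $\Sigma\subset X\setminus\partial_-X$ with $\mathcal N(\Sigma)\le\mathcal N_*$ and $H\le h$. An open inner collar of $\Sigma$ is embedded, and $\Sigma$ minimizes $|\partial E|-\int_Eh$ among graphs in this collar.
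\end{proposition}

\begin{proof}
Take a minimizing sequence of admissible regions. Replace each region $E$ by a minimizer $E_j\subset E$ of $|\partial E'|+\int_{E\setminus E'}h$. Since $h\to\infty$ at $\partial_-X$, the minimizer contains a collar of $\partial_-X$. Its boundary is $C^{1,1}$ by the regularity theory of the obstacle problem, as $n\le6$ (cf.\ \cite[Theorem 1.3]{HI}). Off the obstacle $H=h$, so $Z=0$. On the obstacle the two mean curvatures agree almost everywhere. Thus $\mathcal N$ has not increased, $H\le h$, and $\int(-H-2n)_+^p$ is bounded. Removing a ball from $E_j$ shows that $|\partial E_j\cap B_r(x)|\le Cr^n$ for $r\le\rho(x)/2$.

Let $r(x)$ be the largest radius, up to a fixed small one, of an intrinsic ball about $x\in\partial E_j$ on which the normal oscillates by at most $1/10$. We claim that $r\ge c\rho$. Otherwise, rescale by $r$ at a minimum point of $r/\rho$. The mean curvature tends to zero in $L^p_{\rm loc}$. By $W^{2,p}$ estimates, the hypersurfaces subconverge in $C^1$ to a complete nonflat embedded minimal hypersurface of $\mathbb R^{n+1}$ with Euclidean volume growth. It minimizes area on one side, so it is stable. This contradicts \cite{SS}.

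Next suppose that $\rho_j=\min_{\partial E_j}\rho\to0$, and rescale by $\rho_j$ at a minimum point. By Lemma \ref{kappa}, $\kappa\ge c\rho^{-2}$ where $H\le h/2$. Since $\int\kappa^{p/2}$ is bounded and $p>n$, this set has vanishing measure after rescaling. So the limit is a $W^{2,p}$ graph with $H\ge c>0$ almost everywhere for the upward normal. Its height has an interior minimum, which contradicts the maximum principle.

Thus $\rho$ and $r$ are bounded below. Comparison with a collar of $\partial_-X$ bounds the area. A subsequence converges in $C^1$ and weakly in $W^{2,p}$, and $\mathcal N$ is lower semicontinuous by convexity. Two sheets cannot bound a thin slab of $E_j$, because removing a piece of the slab would lower the minimized quantity. So the inner collars have uniform width, and the last assertions follow.
\end{proof}

\subsection{The first variation}

\begin{proposition}\label{spectral}
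For every Lipschitz function $\varphi$ on $\Sigma$,
\[
\int_\Sigma2|\nabla\varphi|^2+\big(R_\Sigma+(1+\eps)n(n-1)\kappa\big)\varphi^2\ge0 .
\]
\end{proposition}

\begin{proof}
View $\Sigma$ as a graph in an abstract tubular neighborhood of a smooth hypersurface. Let $\xi>0$ be smooth there. Let $\Sigma_t$ be the inner parallel set at distance $t$ in the metric $\xi^{-2}g$. For small $t$ it is a Lipschitz graph that satisfies an exterior ball condition. Its mollifications bound admissible regions. Their mean curvatures are bounded below and converge almost everywhere. Hence $\mathcal N(\Sigma)\le\mathcal N_*\le\mathcal N(\Sigma_t)$, where the pointwise mean curvature is used on $\Sigma_t$.

The normal exponential map of $\Sigma$ is of class $W^{1,p}$ with $p>n$. So it is differentiable almost everywhere and obeys the area formula. Up to a null set, $\Sigma_t$ consists of the endpoints of normal geodesics without focal points. Along such a geodesic the area element $J$ and the mean curvature satisfy
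\[
\dot J=-\xi HJ,\qquad\dot H=\Delta_{\Sigma_t}\xi+(\Ric(\nu,\nu)+|A|^2)\xi .
\]
Here $|\Delta_{\Sigma_t}\xi|\le C(1+|H|)$. From $|A|^2\ge H^2/n$, $p>n$ and \eqref{growth}, both $\dot J$ and $(ZJ)\dot{}$ are at most $C(1+Z)J$. The difference quotients of $ZJ$ therefore have an integrable upper bound. Fatou's lemma gives
\begin{equation}\label{super}
\int_\Sigma\psi\,(\Delta_\Sigma\xi+Q\xi)\le0,\qquad
Q=\Ric(\nu,\nu)+|A|^2+\frac{ZH+\partial_\nu Z}{\psi}.
\end{equation}
Where $\psi=0$, that is $H=h$, we put $Q=\Ric(\nu,\nu)+|A|^2+\partial_\nu h$. Then $Q$ is bounded below. By \eqref{gauss} and \eqref{HJZ},
\[
Q\ge-\tfrac{m-1}{n-1}\big(R_\Sigma+(1+\eps)n(n-1)\kappa\big).
\]

Since $\frac{n-1}{m-1}\le2$, it remains to show that $\int|\nabla\varphi|^2\ge\int Q\varphi^2$ on each component. If $\psi\equiv0$ on the component, it is a smooth $\mu$-bubble that minimizes on one side, and this is its stability inequality. Otherwise let $\xi>0$ be the first eigenfunction of $-\Delta-\min(Q,k)$, with eigenvalue $\lambda$. As $\xi\in W^{2,p}$ and $\psi\in L^{p/(p-1)}$, we may insert $\xi$ in \eqref{super} by approximation. This gives $\lambda\ge0$. Now let $k\to\infty$.
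\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $-\frac{4(n-1)}{n-2}\Delta+R+n(n-1)V\ge0$ on a smooth closed manifold, with $V\ge0$. By H\"older's inequality, each component has Yamabe constant at least $-n(n-1)\|V\|_{n/2}$. Hence $\V\le\int V^{n/2}$.

Approximate $\Sigma$ from inside, in $W^{2,p}$, by smooth separating hypersurfaces. Their metrics converge uniformly and their scalar curvatures converge in $L^{p/2}$. Proposition \ref{spectral} then gives
\[
\V(X)\le(1+\eps)^{n/2}\int_\Sigma\kappa^{n/2}\le(1+\eps)^{n/2}\mathcal N(\partial_+X).
\]
Let $\delta\to0$, then $\eps\to0$, and then let $\rho$ tend to the distance.
\end{proof}

\subsection{Consequences}
If $\varrho$ solves the equation in \eqref{model} and $\varrho(d)=r$, then $y(t)=(\varrho(d-t)/r)^m$ solves \eqref{ode} with $\kappa=r^{-2}$.

\begin{proof}[Proof of Corollary \ref{width}]
Let $w$ be the integral, which we may assume finite. Then $\kappa(H_0,w)=r^{-2}$. For $d>w$ we have $\kappa(H_0,d)<r^{-2}$, by monotonicity and uniqueness for the initial value problem. So a larger width would contradict Theorems \ref{main} and \ref{hyp}. The models \eqref{model} with $\gamma=g_0$ show optimality.
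\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
Let $\kappa$ be slightly larger than $\kappa_\infty(H)$. The solution with $y(0)=1$ and $y'(0)=-mH/n$ reaches zero in finite time. For $H>0$ this is because the corresponding $\mu$ exceeds $\mu_*$, so that $\varrho'$ never vanishes. For $H=0$ it is because $y''<0$. Hence $\lim_{d\to\infty}\kappa(H,d)\le\kappa_\infty(H)$. Apply Theorems \ref{main} and \ref{hyp} to an exhaustion of $X$ by bands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
Cut the end along $\Sigma_r=\{r\}\times M$. If $\partial X=\emptyset$, the remaining manifold is noncompact, because $\Sigma_r$ has nonzero degree. So Corollary \ref{complete} applies.

If $\partial X\ne\emptyset$, first double $X$. The double can be smoothed near the seam with $R\ge-n(n+1)-\eps$ \cite{BH}. Cut one of its two distinguished ends, rescale, and let $\eps\to0$.

In both cases $\int_{\Sigma_r}\kappa_\infty(H)^{n/2}\ge|M|$. On $\Sigma_r$ the area element is $r^n(1+O(r^{-n-1}))$ times that of $g_0$, and
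\[
H^2/n^2=1-r^{-2}-\tfrac{n+1}n\operatorname{tr}\mathsf h\;r^{-n-1}+o(r^{-n-1}).
\]
So the integral equals $|M|\big(1+\frac n2(\mu_*+2\mathfrak m)r^{1-n}+o(r^{1-n})\big)$. Hence $2\mathfrak m\ge-\mu_*$, which is the claim.
\end{proof}

\section{Scalar curvature: a degree estimate}

From now on $(N^n,g)$ is closed, connected and oriented, $n\ge3$ and $\Lambda=n(n-1)$. Unless stated otherwise, $C$ is a dimensional constant. Put
\[
\Cp(E)=\inf\Big\{\int|\nabla\zeta|^2+\zeta^2:\ \zeta\ge1\text{ on }E\Big\},\qquad
\Theta(x)=\tfrac{n-2}nx^{\frac{2n}{n-2}}-x^2+\tfrac2n .
\]
Note that $\Theta(x)\ge c(x-1)^2$ for $x\ge0$. Fix a point $e\in S^n$.

\begin{proposition}\label{degree}
There is $B=B(n)$ with the following property. Let $G:N\to S^n$ be smooth, let $V\ge0$, and suppose that
\[
\int(B|dG|^2-R-\Lambda)_+\phi^2\le\int|\nabla\phi|^2+V\phi^2\quad\text{for all }\phi .
\]
Then $|\deg G|\le C\Cp\{G\ne e\}+C\int(V+V^{n/2})$.
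\end{proposition}

The proof combines graph deformations, which go back to Schoen--Yau \cite{SY}, with a dimension descent. Iterated measure-preserving graph deformations and a related degree estimate are the main tools of \cite{OA}. Our treatment of singular sets follows the conformal blow-up of \cite{BHHSZ,BW}.

\subsection{Stretching in one direction}
For a measure $\mu=e^{-f}dV_g$ let $R_\mu(g)=R+2\Delta f-|\nabla f|^2$ be Perelman's scalar curvature. With $\psi=e^{-f/2}\phi$,
\begin{equation}\label{per}
\int(4|\nabla\psi|^2+R\psi^2)\,dV=\int(4|\nabla\phi|^2+R_\mu\phi^2)\,d\mu .
\end{equation}
For a function $u$ write $s=|\nabla u|$ and $\nu=\nabla u/s$. Let $A$ and $\nabla^\top$ refer to its level sets. Put $\mathcal D(U)=(\dv_\mu U)^2+2U(\dv_\mu U)$.

\begin{lemma}\label{stretch}
Let $U=\beta(u,s)\nu$ be smooth, with $0\le\beta<1$. Define $g'$ by $g'^{-1}=g^{-1}-U\otimes U$, and put $\theta=s\beta\beta_s/(1-\beta^2)$. Where $s>0$,
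\[
R_\mu(g')-R_\mu(g)\ge\mathcal D(U)+\beta^2|A|^2+(\nu\beta)^2+\theta(2-\theta)|\nabla^\top\log s|^2 .
\]
\end{lemma}

\begin{proof}
Write $g=s^{-2}du^2+g_u$ and $\mu=du\,\mu_u$. The Gauss and Riccati equations give
\[
R_\mu(g)=R_{\mu_u}(g_u)-|\nabla^\top\log s|^2-|A|^2-\mathcal D(\nu).
\]
Passing to $g'$ multiplies $s$, $A$ and $\nu$ by $c=\sqrt{1-\beta^2}$, and $\nabla^\top\log(cs)=(1-\theta)\nabla^\top\log s$. For any function $\varphi$ and field $Y$,
\begin{equation}\label{lin}
\mathcal D(\varphi Y)+(Y\varphi)^2=\dv_\mu\big(Y\dv_\mu(\varphi^2Y)\big)+\varphi^2Y(\dv_\mu Y).
\end{equation}
The right side is linear in $\varphi^2$. Hence $\mathcal D(\nu)-\mathcal D(c\nu)=\mathcal D(U)+(\nu\beta)^2+(\nu c)^2$.
\end{proof}

Almost everywhere on $\{s=0\}$ all derivatives of $u$ vanish, so this set can be ignored.

We will solve equations $\dv_\mu(b(s)\nu)+\iota\, b(s)s=h(u-u_0)$ with $\iota\in\{0,1\}$. Here $b$ is smooth, odd and bounded, $b'>0$, $h'>0$ and $h(0)=0$. Differentiating at a maximum of $s$ gives
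\[
h'(u-u_0)(s-|\nabla u_0|)\le|\Ric+\nabla^2f|\sup b .
\]
So a smooth solution exists, by the continuity method in $u_0$, once the maximum principle confines $u-u_0$ to a compact part of the domain of $h$. This holds in both cases below.

\subsection{Dimension descent}

\begin{lemma}\label{descent}
For $k\ge1$ and $L>0$ there are $c_0$ and $C$, depending on $k$ and $L$, with the following property. Let $P^k$ be an oriented Riemannian manifold without boundary. Let $G:P\to\mathbb R^k$ be smooth, with $|dG|\le L$ and $G^{-1}([-1,1]^k)$ compact. Put
\[
\mathcal Q_k(\psi)=\int\tfrac{4(k+1)}k|\nabla\psi|^2+R\psi^2 .
\]
If $V\ge0$ and $\mathcal Q_k(\psi)\ge\int(c_0-V)\psi^2$ on $C_c^\infty(P)$, then $|\deg(G,0)|\le C\int V^{k+1}$.
\end{lemma}

\begin{proof}
For $k=1$ there are $|\deg|$ disjoint arcs of length $2/L$, and it suffices to test with a cosine on each. Let $k\ge2$ and $d=k-1$.

\emph{The weight.} Take a compact domain containing the preimage of the cube in its interior. Minimize $\mathcal Q_k(\psi)+\int(\frac k{k+1}|\psi|^{2+2/k}-c_0\psi^2)$ with Dirichlet conditions. On a component where the minimizer vanishes, use a tiny multiple of the first eigenfunction instead. Put $w=e^\ell=\psi^{2+2/k}$, $V'=w^{1/(k+1)}$ and $\gamma=\frac k{k+1}$. The Euler--Lagrange equation and H\"older's inequality give
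\[
R-2\Delta\ell-\gamma|\nabla\ell|^2\ge c_0-V',\qquad\int w\le\int V^{k+1},
\]
the latter up to an arbitrarily small error.

\emph{The hypersurface.} Write $G=(G_1,G')$. By the coarea formula, choose a generic $|t_0|<\frac14$ such that $\{G_1=t_0,\ |G'|_\infty\le1\}$ has $w$-area at most $2L\int w$. Minimize the $w$-weighted $\mu$-bubble functional with $h=-c\tan\pi(G_1-t_0)$, among sets that agree with $\{G_1<t_0\}$ outside $\{|G_1-t_0|<\frac12,\ |G'|_\infty\le1\}$. The part $\Sigma$ of the boundary over the open cube has $\int_\Sigma w\le2L\int w$, and $G'|_\Sigma$ has degree $\pm\deg G$.

On its regular part $H+\ell_\nu=h$, and
\[
|A|^2+H^2+2H\ell_\nu+\gamma\ell_\nu^2\ge\tfrac k{k-1}H^2+2H\ell_\nu+\tfrac k{k+1}\ell_\nu^2\ge c_kh^2 .
\]
For $c=2\pi L/c_k$ we have $c_kh^2-2|\nabla h|\ge-C$. Stability and the Gauss equation therefore give
\[
\int_\Sigma w\Big[2|\nabla\phi|^2+\big(R_\Sigma-2\Delta_\Sigma\ell-\gamma|\nabla^\Sigma\ell|^2+V'-c_0+C\big)\phi^2\Big]\ge0 .
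\]
Substituting $\phi=w^{-1/2}\psi$ and putting $b=\frac{2(k+1)}{k-1}>2$, we obtain
\begin{equation}\label{stab}
\mathcal Q_d(\psi)\ge\int_\Sigma(c_0-C-V')\psi^2+b\,|\nabla\psi-\psi\nabla\ell/b|^2 .
\end{equation}
Note that $(V'-1)_+^{d+1}\le w$. If $\Sigma$ is smooth over $\{|G'|_\infty\le\frac78\}$, we conclude by induction, applied to $2G'$.

\emph{The singular set.} Otherwise $d\ge7$. Let $S$ be the singular set over that cube, let $\varrho=\operatorname{dist}(\cdot,S)$, and work over $\{|G'|_\infty<\frac34\}$. Constants $C'$ may depend on all the data.

Blow-ups at points of $S$ subconverge to minimizing boundaries, whose singular sets are $\mathcal H^{d-6}$-null. By compactness, each small $S\cap B_R$ is covered by balls of radii $r_i\ge R/C'$ with $\sum r_i^{d-6}\le\frac12R^{d-6}$. By iteration, an $r$-separated subset of $S\cap B_R$ has at most $C'(R/r)^{d-6}$ points. Let $S_i$ be a maximal $2^{-i}$-separated subset of $S$, and put
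\[
\Xi(x)=\sum_{i\ge0}\sum_{z\in S_i}2^{-i(d-5)}\big(4^{-i}+|x-z|^2\big)^{-\frac{d-3}2}.
\]
Here $|x-z|^2$ is the squared distance, smoothed away from the diagonal. Since $H$ is bounded, $\Delta_\Sigma|x-z|^2=2d+O(|x-z|)$. Summing with the counting bound gives
\[
\Xi\asymp\varrho^{-2},\qquad|\nabla\Xi|\le C'\varrho^{-3},\qquad-\Delta_\Sigma\Xi\ge\varrho^{-4}/C'-C' .
\]

Let $u=1+\eps\Xi$, $\hat g=ug$ and $\Psi=u^{(d-2)/4}$. By conformal covariance,
\[
\hat{\mathcal Q}_d(\psi/\Psi)=\mathcal Q_d(\psi)-\tfrac8{d(d-2)}\int\psi^2\,\Delta\Psi/\Psi .
\]
The last term contributes a positive multiple of $-\Delta u/u$ and loses at most $\frac12|\nabla\log u|^2$. Completing the square with $\frac12\psi\nabla\log u$ shows that the last term of \eqref{stab} is at least
\[
\int\psi^2\Big(-\frac{\Delta u}u+\frac12|\nabla\log u|^2-C'\frac{|\nabla u|}u\Big).
\]
Together they add a potential of at least $\eps(\Xi^2/C'-C')/u$. For small $\eps$ this exceeds $c_0(u-1)-1$. So $\hat g$ satisfies the hypothesis of the lemma with the constant $c_0-C-2$ and the function $\hat V=(V'-1)_+/u$. Moreover $\int\hat V^{d+1}\,d\hat A\le\int_\Sigma w$.

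Finally choose a small $y\notin G'(S)$, and let $\hat G=(1+\lambda(\log\Xi))(G'-y)$. Here $\lambda$ rises slowly from $0$ to a large constant, in a region very close to $S$. Since $|d\log\Xi|_{\hat g}$ is bounded and $|dG'|_{\hat g}\to0$ at $S$, we can arrange that $|d\hat G|_{\hat g}\le L+1$ and that $\{|\hat G|_\infty\le\frac12\}$ is compact in the regular part. The degree is unchanged. We conclude by induction, applied to $2\hat G$.
\end{proof}

\subsection{Proof of Proposition \ref{degree}}

\begin{lemma}\label{normal}
There is $B_0(n)$ such that $R\ge B_0|dG|^2-\Lambda$ implies $|\deg G|\le C\int(|G-e|^2+|dG|^2)$.
\end{lemma}

\begin{proof}
Keep $\mu=dV_g$ fixed, and put $D=4\sqrt{n+1}$. Suppose that $|dG|\le D/\eps$ with $\eps\le\frac12$. We describe a step that halves this bound.

Let $h'=B_0+h^2/2D^2$ with $h(0)=0$. For large $B_0$, $h$ blows up at the ends of a short interval. Treat the coordinates $G_i$ in turn. Solve
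\[
\dv_\mu(\eps\nabla u_i/W_i)=\eps^{-1}h(u_i-G_i),\qquad W_i=\sqrt{1+\eps^2|\nabla u_i|^2},
\]
in the current metric, and then add $\eps^2du_i^2$ to that metric. Put $x_i=1-W_i^{-2}$ and $\sigma=u-G$. We have $|\sigma|\le\frac12$ if $B_0$ is large. By Lemma \ref{stretch}, $R_\mu$ increases by at least
\[
\mathcal D_i=\frac{h^2}{\eps^2}+\frac{2h'}{W_i}\langle\nabla u_i,\nabla\sigma_i\rangle
\ge\frac{B_0^2\sigma_i^2}{2\eps^2}+\frac{B_0x_iW_i}{\eps^2}-B_0|dG_i|^2 .
\]

Let $g'$ be the resulting metric and $G'=u/|u|$. Then $G'$ is homotopic to $G$, and $\eps^2|dG'|_{g'}^2\le(1+6|\sigma|)\sum x_i$. In particular $|dG'|_{g'}\le D/2\eps$. Now use $W_i-1\ge x_i/2$ and $6B_0|\sigma|\sum x_i\le\frac12B_0^2|\sigma|^2+18(\sum x_i)^2$. For large $B_0$ we get
\[
\sum\mathcal D_i\ge B_0\big(|dG'|^2_{g'}-|dG|^2\big)+\eps^{-2}\sum x_i(W_i-1).
\]
The last term is at least $\log(dV_{g'}/dV_g)-(n+1)\eps^2$, as one sees by comparing $x_i$ with $\eps^2$. Also $\int\mathcal D_i\,d\mu=-\eps^{-2}\int h^2d\mu$. So $\int|dG|^2d\mu$ does not increase, and $\|G'-G\|_{L^2(\mu)}\le2\eps\|dG\|_{L^2(\mu)}$.

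Start with a small dyadic $\eps$ and iterate up to $\eps=\frac12$. We end with a pair $(g_*,G_*)$ such that
\[
|dG_*|\le D,\qquad R_\mu(g_*)\ge\log\frac{dV_*}{d\mu}-C,\qquad\|G_*-G\|_{L^2(\mu)}\le2\|dG\|_{L^2(\mu)} .
\]
Apply Lemma \ref{descent} on $P=\{|G_*-e|>1\}$, in a stereographic chart, with $V=(c_0-R_\mu(g_*))_+$. This is allowed by \eqref{per}. Since $V^{n+1}dV_*\le C\,d\mu$, we get $|\deg G|\le C\mu(P)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{degree}]
Let $B=B_0+1$. Let $V_1$ be a smooth function slightly larger than $(B|dG|^2-R-\Lambda)_+$. Let $\phi\ge0$ minimize
\[
\int\tfrac{4(n-1)}{n-2}|\nabla\phi|^2+(|dG|^2-V_1)\phi^2+\Lambda\Theta(\phi).
\]
If $\phi\equiv0$, the quadratic part is nonnegative. Small multiples of its first eigenfunction then give arbitrarily small metrics to which Lemma \ref{normal} applies, so $\deg G=0$.

Otherwise $\phi>0$, and $\phi^{4/(n-2)}g$ satisfies the hypothesis of Lemma \ref{normal}. Hence
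\[
|\deg G|\le C|\{G\ne e\}|+C\int\big(\Theta(\phi)+\phi^2|dG|^2\big).
\]
The competitors $1-\zeta$ show that the minimum is at most $C\Cp\{G\ne e\}$. Combine this with the hypothesis and with $V\phi^2\le\frac\Lambda2\Theta(\phi)+C(V+V^{n/2})$.
\end{proof}

\section{Scalar curvature: hyperbolic cross-sections}

We show that metrics of almost least volume behave as if $\Ric\ge-(n-1)$, outside sets of small capacity. The barycenter method of \cite{BCG} applies there, and Proposition \ref{degree} handles the rest.

\subsection{Almost minimizers}
For $\alpha>0$ consider finite covers $M'$ of $M$ and smooth maps $F:(N,g)\to M'$ of nonzero degree with
\begin{equation}\label{class}
R_g\ge\alpha|dF|^2-\Lambda .
\end{equation}
Let $v_\alpha$ be the infimum of $|N|/|M'|$. If $R_g\ge-\Lambda$, then $(1+\eps)g$ satisfies \eqref{class} for small $\alpha$. So it suffices to prove that $v_\alpha\ge1$ for almost every $\alpha$.

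We may pull $F$ back to a further cover and keep a suitable component, without increasing the ratio. By residual finiteness, $M$ has a tower of finite covers whose injectivity radii tend to infinity. On such a cover, collapse a maximal family of disjoint balls of a large radius $R_0(\alpha)$ onto $S^n$. Proposition \ref{degree} then shows that $v_\alpha>0$.

Fix $\alpha$ at which the monotone function $v_\alpha$ is differentiable. Fix a minimizing sequence $F:N_j\to M_j$ such that $M_j$ covers the $j$th member of the tower. We usually omit $j$. Constants $K$ depend only on $M$ and $\alpha$. Write $\|\phi\|^2=\fint|\nabla\phi|^2+\phi^2$.

A sequence of sets is \emph{negligible} if $\Cp(E)=o(|N_j|)$. A sequence of functions is \emph{small} if $\fint\omega^2\phi^2\le o(1)\|\phi\|^2$ for all $\phi$. The letter $\omega$ denotes any nonnegative small sequence.

\begin{lemma}\label{cut}
For each $\eps>0$ there is $\delta>0$, independent of $N$, with the following property. If $b\ge0$ is bounded and $\Cp(E)+\int b\le\delta|N|$, then there is a smooth $0\le\chi\le1$ that vanishes near $E$, with $\Cp\{\chi<1\}\le\eps|N|$ and
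\[
\fint\big(|\nabla\chi|^2+b\,1_{\chi>0}\big)\phi^2\le\eps\|\phi\|^2\quad\text{for all }\phi .
\]
\end{lemma}

\begin{proof}
Add $(1-\Delta)^{-1}b$ to a multiple of a heat-smoothed equilibrium potential of a neighborhood of $E$. This gives $w>0$ with $(1-\Delta)w\ge b$, $w\ge1$ on $E$, and $\fint w\le C\sqrt\delta$. Testing with $\phi^2/w$ and with $\min(w,t)$ gives
\[
\fint\Big(\frac bw+\frac12|\nabla\log w|^2\Big)\phi^2\le2\|\phi\|^2,\qquad\Cp\{w>t\}\le\frac1t\int w .
\]
Let $\chi$ be a slowly varying function of a $C^1$-close smoothing of $\log w$, equal to $0$ for $w\ge\eps/4$ and to $1$ for $w\le t(\eps)$.
\end{proof}

So each negligible set has a \emph{cutoff} $\chi$, which vanishes near it, has small gradient, and equals $1$ off a negligible set. Likewise a function that tends to $0$ in $L^2$ is small off a negligible set.

Let $\mu=dV_g$. Take any metric $g'$ on $N_j$, with $dV_{g'}=W\mu$, and any $\alpha'>0$. Since $v_{\alpha'}>0$, there is a conformal metric $\psi^{4/(n-2)}g'$ with $R-\alpha'|dF|^2=-\Lambda$. Its volume is at least $v_{\alpha'}|M_j|$. Multiply the equation for $\psi$ by $\psi$, integrate, and use \eqref{per} with $\phi=\psi\sqrt W$:
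\begin{multline}\label{almost}
\fint4|\nabla\phi|^2_{g'}+\big(R_\mu(g')-\alpha'|dF|^2_{g'}+\Lambda\big)\phi^2+\Lambda W\Theta(\phi/\sqrt W)\\
\le2(n-1)\Big(\fint W-v_{\alpha'}\frac{|M_j|}{|N_j|}\Big).
\end{multline}
Take $g'=g$ and $\alpha'=\alpha-t$, with $t=t_j\to0$ slowly. The right side is at most $Kt$. So $\{\phi<\frac12\}$ is negligible, and
\begin{equation}\label{energy}
\fint|dF|^2\le K\quad\text{off a negligible set.}
\end{equation}

\begin{lemma}\label{vary}
Let $U$ be uniformly bounded vector fields, and let $g_t^{-1}=g^{-1}-tU\otimes U$. Suppose that for $0<t<t_0$,
\[
R_\mu(g_t)-\alpha|dF|^2_{g_t}\ge-\Lambda+t(\dv Y+q),\qquad q\ge c|Y|^2-C'-\omega^2,
\]
with $t_0$, $c$, $C'$ independent of $j$. Then there are functions $\phi$ with $\|\phi-1\|\to0$ and $\fint\phi^2(q-(n-1)|U|^2)\le o(1)$.
\end{lemma}

\begin{proof}
Use \eqref{almost} with $g'=g_t$, $\alpha'=\alpha$ and $t=t_j\to0$ slowly. Here $W=1+\frac t2|U|^2+O(t^2)$. Integrating $\dv Y$ by parts gives
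\[
c'\|\phi-1\|^2+t\fint\phi^2(q-t|Y|^2)\le(n-1)t\fint|U|^2+O(t^2).
\]
The lower bound on $q$ yields $\|\phi-1\|^2=O(t)$ and $\fint\phi^2|Y|^2=O(1)$. Now divide by $t$.
\end{proof}

\subsection{Gradient estimates}

\begin{proposition}\label{grad}
Let $v$ be smooth functions, bounded above and below by positive constants independent of $j$. Assume one of the following:
\begin{itemize}
\item[a)] $\lambda=n^2$, $\max v\le(1+n^{-2})\min v$, and $(d\log v)^2\le L^2\alpha F^*g_0$;
\item[b)] $0<\lambda\le1\le L$ and $|\nabla\log v|\le L+\omega$.
\end{itemize}
Then there are smooth functions $p$ with $\min v\le p\le\max v$ such that, off a negligible set, $\Delta p=\lambda(p-v)$, $s:=|\nabla\log p|\le CL$, and $\fint|\nabla^2p|^2$ is bounded. In case \textup{b)}, integrating off that set,
\begin{equation}\label{moment}
\fint p\,s^{4n+4}\le(n-1)(n-1+\lambda)\fint p\,s^{4n+2}+C\lambda L^{4n+2}\fint v+o(1).
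\end{equation}
\end{proposition}

\begin{proof}
Let $L_0=(n^2+1)L$. Let $b(s)$ be bounded, concave and strictly increasing, with $b=s$ on $[0,3L_0]$. Solve $\dv(pb\nu)=\lambda(p-v)$ for $u=\log p$. Put $\rho=\lambda v/p$ and $\sigma=\lambda-\rho$. Then
\[
b\operatorname{tr}A+\nu b=\sigma-bs,\qquad\nu\sigma=\rho(s-\nu\log v).
\]

Let $\Psi(s)$ be the square of a smooth, nonnegative, nondecreasing function of $s^2$, constant for $s\ge3L_0$. Take $U=\sqrt{p\Psi}\,b\nu$. By Lemma \ref{stretch} and \eqref{lin}, the increase of $R_\mu-\alpha|dF|^2$, divided by $t$, is at least
\begin{multline*}
\dv\big(pb(\Psi\sigma+\Psi'b\,\nu s)\nu\big)+\tfrac12p\Psi'bb'|\nabla s|^2\\
+p\Psi\Big[b\,\nu\sigma-b^2\nu s+b^2|A|^2+(\nu b)^2+\tfrac{bb'}s|\nabla^\top s|^2+\alpha b^2|dF(\nu)|^2\Big].
\end{multline*}
Now write
\[
b^2|A|^2=b^2\big|A+\tfrac s{n-1}g\big|^2+\tfrac1{n-1}\big(b^2s^2-2bs\sigma+2bs\,\nu b\big).
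\]
The terms linear in $\nu s$ add up to $-\dv(p\Pi b\nu)+p\sigma\Pi$. Here $\Pi'=\Psi(b-\frac2{n-1}sb')$ and $\Pi(0)=0$, so $0\le\Pi\le\Psi bs$. The increase is therefore at least $\dv Y+q$, with
\begin{gather*}
Y=pb(\Psi\sigma+\Psi'b\,\nu s-\Pi)\nu,\qquad q=p\Psi(\mathcal G+\mathcal K)+\tfrac12p\Psi'bb'|\nabla s|^2,\\
\mathcal G=\frac{b^2s^2}{n-1}+\Big(\frac{2\rho}{n-1}-\sigma_+\Big)bs-\rho b\,\nu\log v+\alpha b^2|dF(\nu)|^2,\\
\mathcal K=b^2\big|A+\tfrac s{n-1}g\big|^2+(\nu b)^2+\tfrac{bb'}s|\nabla^\top s|^2 .
\end{gather*}

For $s\ge L_0$ we have $\mathcal G-(n-1)b^2\ge cs^2-\omega$. In case a) this holds because $|\sigma|\le1$ and the last two terms of $\mathcal G$ are together at least $-\rho^2L^2/4$. In case b) it holds because $\frac{2s}{n-1}\ge L$ and $bs\ge2n^2$. So Lemma \ref{vary} applies. We use it three times.

First take $\Psi=0$ on $[0,L_0]$, with $\Psi'>0$ on $(L_0,3L_0)$. Then $\fint\phi^2(\Psi+\Psi'|\nabla s|^2)\to0$. Hence $\{s\ge2L_0\}$ is negligible, and off this set $p$ solves the linear equation.

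Next take $\Psi=1$. Where $b=s$ we have $\mathcal K\ge\frac12|\nabla^2u|^2-s^4$. This gives the Hessian bound.

Finally, $\Psi=s^{4n}$ on $[0,2L_0]$ gives \eqref{moment}. The negligible set contributes at least $-o(1)$, by the lower bound on $q$.
\end{proof}

\subsection{Barycenter maps}
Let $T$ be large, and let $M'$ be a member of the tower with injectivity radius above $100T$. We use kernels $\vartheta(y,z)=\vartheta(d(y,z))$ on $M'$ that are equal, for $d\le10T$, to
\[
\vartheta_1=\frac{d^2}{2T}\qquad\text{or}\qquad\vartheta_2=\frac{d^2}{2T}+\log\cosh d .
\]
They are constant for $d\ge20T$, with $0\le\vartheta'\le C$ and $|\vartheta''|\le C/T$ in between.

For a probability measure $\pi$ put $\mathcal B(y)=\int\vartheta(y,\cdot)\,d\pi$. There is $\eps_0(n)$ with the following property. If $\mathcal B(z)\le\eps_0T$, then $\pi$ has mass at most $2\eps_0$ outside $B(z,T)$, and so $\nabla^2\mathcal B\ge1/2T$ on $B(z,3T)$. Thus $\mathcal B$ has a unique minimizer in this ball, within distance $2\sqrt{T\mathcal B(z)}$ of $z$. We call it the barycenter.

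We project maps from $M_j$ to $M'$, and lift nearby maps back, without changing notation. Fix a smooth $\eta_0$ with values in $[0,1]$, equal to $1$ on $(-\infty,\frac12]$ and supported in $(-\infty,1)$.

\begin{lemma}\label{lip}
There are maps $F'\simeq F$ and a negligible set $E$ with $|dF'|\le K+\omega+C|dF|1_E$.
\end{lemma}

\begin{proof}
Fix $T$, and let $\mathcal R=n^2(n^2-\Delta)^{-1}$. For $\varphi\in C^\infty(M')$, apply case a) of Proposition \ref{grad} to $v=c+\varphi\circ F$, with $c$ large. Caccioppoli's inequality gives $\fint\chi^2|\nabla(p-\mathcal Rv)|^2\to0$ for a cutoff $\chi$. Hence
\[
|\nabla\mathcal R(\varphi\circ F)|\le K\operatorname{Lip}\varphi+\omega\quad\text{off a negligible set.}
\]
This holds simultaneously for a compact smooth family of functions $\varphi$. Indeed $\fint|\nabla\mathcal Rf|^2\le C\sup f^2$, so the Sobolev inequality in the parameters reduces the claim to finite nets.

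Put $\mathcal B(x,y)=\mathcal R[\vartheta_1(y,F)](x)$. Since $|\nabla_y\nabla_z\vartheta_1|\le C/T$, off a negligible set we have
\[
|\nabla_x\mathcal B|\le K+\omega,\qquad|\nabla_x\nabla_y\mathcal B|\le K/T+\omega\qquad\text{for all }y .
\]
Let $S(x)=\mathcal B(x,F(x))/T$. The resolvent equation gives
\[
n^2TS=\dv\big[(\nabla_x\mathcal B)(x,F(x))\big]-\langle\nabla_y\nabla_x\mathcal B,dF\rangle .
\]
With \eqref{energy} we get $\fint\chi(S+|\nabla S|^2)\le K/T^2+o(1)$. So $\{S>\eps_0/2\}$ has capacity at most $(K/T^2+o(1))|N_j|$.

Where $S\le\eps_0$ and $\chi>0$, the barycenter $\bar F$ satisfies $|d\bar F|\le K+\omega$. Move from $F$ towards $\bar F$ along the geodesic, by the fraction $\chi\eta_0(S/\eps_0)$. Since $T|\nabla S|\le K+\omega+C|dF|$, the resulting map has $|dF'|\le K+\omega+C|dF|$ everywhere. Now let $T\to\infty$ slowly with $j$.
\end{proof}

\begin{lemma}\label{natural}
For each $\eps>0$ there are $K_1\ge1$, maps $\hat F\simeq F$, a negligible set $E$ and smooth functions $0\le\eta\le1$ such that, for large $j$:
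\begin{itemize}
\item[a)] $|d\hat F|\le K_1+\omega+C|dF|1_E$, and $|d\hat F|\le K_1$ on $\{\eta>0\}$;
\item[b)] $\fint\big(|\nabla\eta|^2+1_{\eta>0}|\nabla d\hat F|^2\big)$ is bounded;
\item[c)] $\fint1_{\eta>0}|\Jac\hat F|\le1+\eps$ and $K_1^n\fint1_{\eta<1}\le\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a$ range over a maximal $1$-separated subset of $M'$. Let $d_a$ be smooth, within $1$ of $d(\cdot,a)$, with $|\nabla d_a|\le2$. Put $v_a=e^{-nd_a}/\sum_{a'}e^{-nd_{a'}}$. Then $|\nabla\log v_a|\le C$ and $\sum v_ae^{d_a/2}\le C$.

Apply case b) of Proposition \ref{grad} to $(v_a\circ F')^\chi$, where $\chi$ is a cutoff for the set in Lemma \ref{lip}. This gives functions $p_a$. From now on we work off a negligible set. There $|\nabla\log p_a|\le K$. Caccioppoli's inequality gives $\sum p_a\to1$ in $W^{1,2}$, and hence uniformly after enlarging the negligible set. Put $J=\sum p_a|\nabla\log p_a|^2$. Sum \eqref{moment} over $a$ and use H\"older's inequality. For small $\lambda$, independent of $T$, we get
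\[
\fint J^{n/2}\le(1+\eps/2)(n-1)^n .
\]

Let $D=\sum p_ae^{\tau d_a(F')}$. Multiply the equation for $p_a$ by a cutoff times $e^{\tau d_a(F')}$, sum and integrate. This gives $\lambda\fint D\le C\lambda+K\tau\fint D+o(1)$. Fix $\tau>0$ small and independent of $T$, so that $\fint D\le C$.

On $\{\log D\le2\sqrt T\}$, the normalized measure $\pi\propto\sum p_a\delta_a$ has mass at most $T^{-2}$ outside $B(F',T^{2/3})$. Let $\bar F$ be its barycenter for $\vartheta_2$. Then $d(F',\bar F)\le CT^{5/6}$ and $|d\bar F|\le KT$. Locally $\bar F$ is a smooth function of the $p_a$, with derivatives bounded independently of $j$. So $\nabla d\bar F$ is bounded in $L^2$.

Differentiating $\sum p_a\,d\vartheta_2(\bar F,a)=0$ and using the Cauchy--Schwarz inequality gives
\[
|\Jac\bar F|\le(1+o(1))\Big(\frac Jn\Big)^{n/2}\frac{\sqrt{\det Q}}{\det\nabla^2\mathcal B},\qquad Q=\int d\vartheta_2\otimes d\vartheta_2\,d\pi .
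\]
The function $f=\log\cosh d$ satisfies $\nabla^2f=g_0-df\otimes df$. Let $\mathsf H_0$ be the integral of $df\otimes df$ over $B(F',T^{2/3})$. Put $\mathsf H=(\mathsf H_0+CT^{-2}I)/(1+nCT^{-2})$. For large $T$,
\[
\operatorname{tr}\mathsf H\le1,\qquad Q\le(1+CT^{-1/6})\mathsf H,\qquad\nabla^2\mathcal B\ge I-\mathsf H .
\]
For $n\ge3$, every positive $\mathsf H$ of trace at most $1$ satisfies $\sqrt{\det\mathsf H}/\det(I-\mathsf H)\le(\sqrt n/(n-1))^n$ \cite[Appendix B]{BCG}. This gives the Jacobian bound for large $T$.

Define $\hat F$ by moving from $F'$ towards $\bar F$ by the fraction $\chi\eta_0(\log D/2\sqrt T)$, where $\chi$ is a cutoff for all the sets discarded so far. Let $\eta=\chi'\eta_0(\log D/\sqrt T)$, where $\chi'$ is a cutoff for $\{\chi<1\}$. Then a) holds with $K_1=KT$, while $\fint1_{\eta<1}\le Ce^{-\sqrt T/2}+o(1)$. Take $T$ large.
\end{proof}

\subsection{Proof of Theorem \ref{hyp}}
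Suppose that $v_\alpha=1-2\delta<1$. Apply Lemma \ref{natural} with $\eps\ll\delta$. The image of $\{\eta>0\}$ misses a set $O\subset M_j$ with $|O|\ge\delta|M_j|$. We will collapse small ellipsoids about points of $O$ and contradict Proposition \ref{degree}. Choose small numbers $\tau$, $\tau'$, $r$, in this order, all independent of $j$.

\emph{Multiplicity.} Let $\zeta=\eta\,(1-\eta_0(|\Jac\hat F|/\tau))$. The function $y\mapsto\sum_{\hat F(x)=y}\zeta(x)$ vanishes on $O$. Its total variation is at most $K_1^{n-1}\int|\nabla\zeta|=O(|M_j|)$. Therefore
\begin{equation}\label{BV}
\int_O\big|\{\zeta=1\}\cap\hat F^{-1}B(y,2K_1r)\big|\,dy\le C'r^{n+1}|M_j|,
\end{equation}
where $C'$ is independent of $r$ and $j$.

\emph{Ellipsoids.} Let $\chi$ be a cutoff for $E$. Apply Lemma \ref{cut} to a large constant multiple of $g$, using b) of Lemma \ref{natural}. We obtain $\eta'\le\eta$, vanishing on $\{\chi<1\}$, with $|\{\eta'<\eta\}|\le\tau'|N_j|$. The function $b=|\nabla\eta'|^2+1_{\eta'>0}|\nabla d\hat F|^2$ satisfies
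\begin{equation}\label{form}
\int b\phi^2\le\int\tau'|\nabla\phi|^2+C'\phi^2 .
\end{equation}
Define an endomorphism of $\hat F^*TM_j$ by
\[
\mathsf A=\big(\eta'\,d\hat F\,d\hat F^*+(\tau^2+(1-\eta')K_1^2)I\big)^{1/2}.
\]
Then $\tau\le\mathsf A\le2K_1$ and $|\nabla\mathsf A|^2\le C(\tau,K_1)b$. Off $E$ we have $|\mathsf A^{-1}d\hat F|\le C+\omega$. Where $\eta'=1$ and $\zeta<1$ we have $\det\mathsf A\le C(K_1)\tau$. Put
\begin{gather*}
\mathcal E_y=\{x:|\mathsf A^{-1}\exp_{\hat F(x)}^{-1}y|\le r\},\qquad\mathcal U_y=\hat F^{-1}B(y,4K_1r),\\
c(y)=r^{-n}\big(|\mathcal E_y|+\tau|\mathcal U_y|\big).
\end{gather*}
By Fubini's theorem, \eqref{BV} and c) of Lemma \ref{natural},
\[
\int_Oc\le C\int_{\zeta<1}\det\mathsf A+\big(C'r+C(K_1)\tau\big)|M_j|\le C\eps|M_j| .
\]
So $c\le C\eps/\delta$ on half of $O$. Let $R_0=R_0(\alpha)$ be large, and let $\mathcal Y$ be a maximal $10K_1R_0$-separated subset of that half. Then $\#\mathcal Y\ge c'|M_j|$, with $c'>0$ independent of $j$.

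\emph{The map.} Let $\Pi:\mathbb R^n\to S^n$ have degree one and equal $e$ outside the unit ball. Put $\varrho=r\chi+R_0(1-\chi)$. If $\hat F(x)\in B(y,3K_1R_0)$ with $y\in\mathcal Y$, set
\[
G(x)=\Pi\big(\varrho^{-1}\mathsf A^{-1}\exp_y^{-1}\hat F(x)\big),
\]
with $\mathsf A$ transported radially to $y$. Elsewhere set $G=e$. Deforming $\varrho\mathsf A$ to the identity shows that $|\deg G|\ge\#\mathcal Y$.

Where $\chi<1$, $\mathsf A$ is a constant scalar, and $\varrho=R_0$ near $E$. Hence, for large $R_0$ and small $r$,
\[
B|dG|^2\le\alpha|dF|^2+\omega^2+C_r1_{\chi<1}+\sum_{\mathcal Y}1_{\mathcal E_y}\big(Cr^{-2}+C(\tau,K_1)b\big),
\]
where $C_r$ is independent of $j$.

To estimate the last term, let $\xi=\chi\,\eta_0(d(\hat F,\mathcal Y)/4K_1r)$. This function equals $1$ on $\mathcal E_y\cap\{\chi=1\}$, and $|\nabla\xi|\le Cr^{-1}\sum1_{\mathcal U_y}+\omega$. Apply \eqref{form} to $\xi\phi$. For small $\tau'$ and $r$, and in view of \eqref{class}, the hypothesis of Proposition \ref{degree} holds with
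\[
V=r^{-2}\sum_{\mathcal Y}\big(C1_{\mathcal E_y}+\tau1_{\mathcal U_y}\big)+C_r1_{\chi<1}+o(1).
\]
The function $\xi$ also shows that $\Cp\{G\ne e\}\le Cr^{-2}\sum|\mathcal U_y|+o(|M_j|)$. Since $n\ge3$, we have $r^{-2}\le\tau r^{-n}$ for $r\le\tau$. Proposition \ref{degree} now gives
\[
\#\mathcal Y\le C\sum_{\mathcal Y}c(y)+o(|M_j|)\le\big(C\eps/\delta+o(1)\big)\#\mathcal Y .
\]
This is impossible for small $\eps$. Hence $v_\alpha\ge1$, which proves the first assertion.

A separating hypersurface of $X$ is homologous to $\partial_+X$, so one of its components has nonzero degree. This proves the second assertion. \qed

\end{document}
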